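\documentclass[a4paper,oneside,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TT}{\mathbb T}
\newcommand{\AD}{\mathcal A(\mathbb D)}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\reg}{\boldsymbol\lambda}

\begin{document}

\title[Polynomially bounded operators without dilations]{Polynomially bounded operators that have no spectral dilation on any Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47A60; Secondary 47A20, 47A65, 46L07.}

\keywords{Polynomially bounded operator, dilation, operator-valued measure, quasisimilarity, Riesz product, right-angled Artin group}

\begin{abstract}
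Pisier's solution of the Halmos problem shows that a polynomially bounded operator need not have a unitary dilation, even up to similarity. His operator does have a dilation on a Banach space, because its powers are the moments of an operator-valued measure on the unit circle. We construct polynomially bounded operators on Hilbert space for which no such measure exists. Equivalently, their functional calculus has no bounded linear extension from the disk algebra to $C(\TT)$. The examples are cyclic and have polynomial bound arbitrarily close to $1$. They can be chosen to be quasisimilar to the unilateral shift, or quasisimilar to the bilateral shift, or to differ from the identity by a trace class operator. The construction uses Riesz products with coefficients in a right-angled Artin group.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\mathcal L(\mathcal H)$ the algebra of bounded operators on a complex Hilbert space $\mathcal H$, and by $\AD\subset C(\TT)$ the disk algebra. For $T\in\mathcal L(\mathcal H)$ put
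$$M_{pb}(T)=\sup\{\|p(T)\|:\ p\text{ is a polynomial},\ \|p\|_\infty\le1\}.$$
If $M_{pb}(T)<\infty$, then $T$ is {\it polynomially bounded}, and $p\mapsto p(T)$ extends to a bounded homomorphism $u_T\colon\AD\to\mathcal L(\mathcal H)$. The same terminology applies to operators on Banach spaces.

A {\it representing measure} for $T$ is a function $E$ from the Borel subsets of $\TT$ to $\mathcal L(\mathcal H)$ such that $(E(\cdot)x,y)$ is a complex measure and
\begin{equation}\label{11}
(T^jx,y)=\int_\TT z^j\,d(E(z)x,y),\qquad j\ge0,
\end{equation}
for all $x,y\in\mathcal H$. No positivity is required of $E$. For a linear mapping $u\colon\AD\to\mathcal L(\mathcal H)$ put
$$\ext(u)=\inf\{\|\Phi\|:\ \Phi\colon C(\TT)\to\mathcal L(\mathcal H)\text{ is linear},\ \Phi|_{\AD}=u\},$$
and put $M_{ext}(T)=\ext(u_T)$. A representing measure exists exactly when $M_{ext}(T)<\infty$, and exactly when $T$ has a dilation to a polynomially bounded invertible isometry on some Banach space, see Proposition \ref{prop11}.

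By the Sz.-Nagy dilation theorem [SFBK], every operator similar to a contraction has a representing measure. Paulsen's criterion and the Arveson--Wittstock extension theorem give a more precise statement, see [Pa]:

{\it A polynomially bounded operator $T$ is similar to a contraction precisely when $u_T$ has a completely bounded linear extension to $C(\TT)$.}

Halmos [H] asked whether all polynomially bounded operators are similar to contractions, and Pisier [Pi] showed that they are not; see also [DP]. Gamal' [G] perturbed finite dimensional versions of Pisier's operator and obtained cyclic counterexamples, which are quasisimilar to a $C_0$-contraction, to the unilateral shift, or to the bilateral shift.

These results exclude completely bounded extensions. They leave open whether polynomial boundedness is always explained by a dilation, once the dilation space is allowed to be a Banach space:

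{\it Does every polynomially bounded operator on a Hilbert space have a representing measure?}

Several facts point to a positive answer. For fixed $x$ and $y$, a scalar measure with the moments $(T^jx,y)$ exists by the Hahn--Banach theorem. Such measures are a basic tool in the study of polynomially bounded operators [M], [K]. For fixed $x$, there is even an $\mathcal H$-valued measure with the moments $T^jx$. Indeed, by a theorem of Bourgain [Bo], every bounded operator from $\AD$ to a Hilbert space is $2$-summing, and so extends to $C(\TT)$. Finally, Pisier's operator has a representing measure, and so does every polynomially bounded Foguel--Hankel operator (Proposition \ref{prop13}).

We show that the answer is nevertheless negative. Our main result is Theorem \ref{thm72}:

{\it For every $\varepsilon>0$ there is a cyclic operator $T$ on a Hilbert space such that $M_{pb}(T)\le1+\varepsilon$ and $T$ has no representing measure. One can require any one of the following: $I-T$ is of trace class and $T$ is quasisimilar to a $C_0$-contraction; $T$ is quasisimilar to the unilateral shift; $T$ is quasisimilar to the bilateral shift.}

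Thus, in the existence theorems of [Pi] and [G] quoted above, ``is not similar to a contraction'' can be replaced by ``has no dilation to a polynomially bounded invertible isometry on any Banach space''. We know of no earlier example, cyclic or not, of a polynomially bounded Hilbert space operator without a representing measure. Theorem \ref{thm71} is a quantitative version: for arbitrarily large $N$ there are matrices $R$ with $R^N=\mathbb O$, $M_{pb}(R)\le1+\varepsilon$, and $M_{ext}(R)\ge c_\varepsilon(\log N)^{1/4}$.

The idea is as follows. We take a group with a rectangular array of generators $s_{ik}$, in which the generators of each row commute and the generators of each column commute. A Riesz product is attached to each row, and these products define a mapping $\delta$ from $\AD$ to the group algebra. The generators $s_{ik}$ occur in the products only at the frequencies which analytic functions do not see. An extension of $\delta$ must assign coefficients to $s_{ik}$ at these frequencies. Paley's inequality along the rows forces the coefficients to be bounded away from zero on average. The same inequality along the columns forces them to be small. On the other hand, different rows are sufficiently close to being free for $\delta$ to be a corner of a bounded homomorphism.

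Section 2 reduces the main result to a statement on nilpotent matrices. Sections 3 and 4 collect the tools from function theory and group theory. The mapping $\delta$ is defined in Section 5, where its extensions are estimated from below. The homomorphism is constructed in Section 6, and the main results are deduced in Section 7. The remainder of the Introduction fixes notation and records three elementary facts.

The normalized Lebesgue measure on $\TT$ is denoted by $m$. The unilateral shift $S$ and the bilateral shift $U$ are multiplication by $z$ on $H^2$ and on $L^2=L^2(\TT,m)$. For an inner function $\theta$, $T_\theta$ is the compression of $S$ to $\mathcal K_\theta=H^2\ominus\theta H^2$. A {\it quasiaffinity} is a bounded injective operator with dense range. We call $T$ and $R$ {\it quasisimilar}, and write $T\sim R$, if $XT=RX$ and $YR=TY$ for some quasiaffinities $X$ and $Y$. Quasisimilarity preserves cyclicity, and $S$, $U$, $T_\theta$ are cyclic.

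\begin{proposition}\label{prop11} For $T\in\mathcal L(\mathcal H)$ the following are equivalent.

{\rm (i)} $T$ is polynomially bounded and $M_{ext}(T)<\infty$.

{\rm (ii)} $T$ has a representing measure.

{\rm (iii)} There are a Banach space $\mathcal X$, a polynomially bounded invertible isometry $V$ on $\mathcal X$, and bounded operators $J\colon\mathcal H\to\mathcal X$, $P\colon\mathcal X\to\mathcal H$ such that $T^j=PV^jJ$ for all $j\ge0$.

These conditions hold whenever $T^j=PV^jJ$, $j\ge0$, where $V$ is a scalar type spectral operator on a Banach space and $\sigma(V)\subset\overline{\mathbb D}$.
\end{proposition}

\begin{proof} The Riesz representation theorem gives (i)$\Rightarrow$(ii). If $E$ is a representing measure, then its values are bounded in norm by the uniform boundedness principle. Integration against $E$ therefore gives (i).

If $\Phi$ is a bounded extension of $u_T$, let $\mathcal X$ be the projective tensor product $C(\TT)\widehat\otimes\mathcal H$, and put $V(h\otimes x)=zh\otimes x$, $Jx=1\otimes x$, $P(h\otimes x)=\Phi(h)x$. This gives (iii). Conversely, assume (iii). A trigonometric polynomial has the form $q=z^{-j}p$ with $p$ analytic, so $\|q(V)\|=\|p(V)\|\le M_{pb}(V)\|q\|_\infty$. Thus $q\mapsto Pq(V)J$ gives (i).

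In the last assertion $V$ has a bounded $C(\overline{\mathbb D})$-functional calculus. It suffices to compose this calculus with harmonic extension. \end{proof}

\begin{lemma}\label{lem12} Let $T$ and $R$ be polynomially bounded Hilbert space operators.

{\rm (i)} If $R^j=PT^jJ$ for all $j\ge0$, then $M_{ext}(R)\le\|P\|\|J\|M_{ext}(T)$. This applies when $R$ is similar to $T$, or is a diagonal block of a triangular form of $T$.

{\rm (ii)} If $\psi$ is a conformal automorphism of $\mathbb D$, then $M_{pb}(\psi(T))=M_{pb}(T)$ and $M_{ext}(\psi(T))=M_{ext}(T)$.

{\rm (iii)} If $T$ and $R$ act on the same space and $\eta=\sum_{j\ge0}\|T^j-R^j\|$, then $M_{pb}(R)\le M_{pb}(T)+\eta$ and $M_{ext}(R)\le M_{ext}(T)+\eta$.
\end{lemma}

\begin{proof} Let $\Phi$ be $u_T$ or an extension of $u_T$. Use, respectively, the mappings $h\mapsto P\Phi(h)J$, $h\mapsto\Phi(h\circ\psi)$, and $h\mapsto\Phi(h)+\sum_{j\ge0}\widehat h(j)(R^j-T^j)$. \end{proof}

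The next proposition is not used later. It shows that our examples cannot be found in the class considered in [Pi] and [DP]. For the particular operators of [Pi], it also follows from the $BMO$ estimate given there.

\begin{proposition}\label{prop13} Let $S_1$ and $S_2$ be unilateral shifts of arbitrary multiplicities, and let $S_1^\ast\Gamma=\Gamma S_2$. If the Foguel--Hankel operator
$$T=\begin{pmatrix}S_1^\ast&\Gamma\\ \mathbb O&S_2\end{pmatrix}$$
is polynomially bounded, then it has a representing measure.\end{proposition}

\begin{proof} The diagonal entries are contractions, so only the corner $p\mapsto\Gamma p'(S_2)$ of $u_T$ has to be extended. The estimate $\|\Gamma f'(S_2)\|\le M_{pb}(T)\|f\|_\infty$ passes from polynomials to entire functions $f$. For a trigonometric polynomial $q$ put $q_+=\sum_{j\ge1}\widehat q(j)z^j$. If $q$ is real and $\|q\|_\infty\le1$, then $|\operatorname{Re}q_+|\le1$, whence
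$$\|\Gamma q_+'(S_2)\|=\|\Gamma(\exp q_+)'(S_2)\exp(-q_+)(S_2)\|\le e^2M_{pb}(T).$$
Thus $q\mapsto\Gamma q_+'(S_2)$ is bounded in the uniform norm. \end{proof}

\section{From matrices to operators quasisimilar to isometries}

We use the following result from [G, Corollary 2.3 and Propositions 2.4, 2.6, 2.7].

\begin{proposition}\label{prop21} Let $T_0\in\mathcal L(\mathcal H)$ be polynomially bounded, let $\theta$ be inner, and let $g\in H^\infty$ be outer. Suppose that quasiaffinities $X\colon\mathcal K_\theta\to\mathcal H$ and $Y\colon\mathcal H\to\mathcal K_\theta$ satisfy $XT_\theta=T_0X$, $YT_0=T_\theta Y$, and $YX=g(T_\theta)$. Then there are polynomially bounded operators
$$T_1=\begin{pmatrix}V_1&\ast\\ \mathbb O&T_0\end{pmatrix}\sim S
\qquad\text{and}\qquad
T_2=\begin{pmatrix}T_1&\ast\\ \mathbb O&V_2^\ast\end{pmatrix}\sim U,$$
where $V_1$ and $V_2$ are isometries.\end{proposition}

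The device of moving finite dimensional blocks towards the point $1$ by M\"obius transformations is also taken from [G]. We apply it to blocks with simple eigenvalues, which lets us take $g(z)=1-z$.

\begin{theorem}\label{thm22} Let $M>1$, and let $\{R_N\}_{N\ge1}$ be nilpotent matrices such that $\sup_NM_{pb}(R_N)<M$ and $\sup_NM_{ext}(R_N)=\infty$. Then there are operators $T_0$, $T_1$, $T_2$ with polynomial bounds less than $M$ and without representing measures, such that $I-T_0$ is of trace class, $T_0\sim T_B$ for a Blaschke product $B$ with simple zeros in $(0,1)$, $T_1\sim S$, and $T_2\sim U$.\end{theorem}

\begin{proof} Write $R_N$ in strictly upper triangular form, and add a small diagonal matrix with distinct positive entries. The quantity $\eta$ of Lemma \ref{lem12} (iii) tends to zero with the perturbation, by the Cauchy formula on the circle $|z|=1/2$. So, keeping both assumptions on the bounds, we may replace $R_N$ by a matrix with simple eigenvalues in $(0,1)$. Fix a basis of unit eigenvectors of $R_N$, and let $C_N\ge1$ be the largest norm of a vector of the biorthogonal basis. Put
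$$\varrho(\lambda,\nu)=\Bigl|\frac{\lambda-\nu}{1-\lambda\nu}\Bigr|,\qquad
c_N=\min_{\lambda\in\sigma(R_N)}\ \prod_{\nu\in\sigma(R_N)\setminus\{\lambda\}}\varrho(\lambda,\nu).$$

Let $\psi_N(z)=(z+w_N)/(1+w_Nz)$ and $\Lambda_N=\psi_N(\sigma(R_N))$. Choose $w_N\in(0,1)$ successively, so close to $1$ that
\begin{equation}\label{21}
\prod_{\lambda\in\Lambda_N}\ \prod_{\nu\in\Lambda_1\cup\dots\cup\Lambda_{N-1}}\varrho(\lambda,\nu)\ge2^{-2^{-N}},\qquad
C_N\sum_{\lambda\in\Lambda_N}\Bigl(\frac{1-\lambda}{c_N}\Bigr)^{1/2}\le2^{-N}.
\end{equation}
Put $T_0=\oplus_N\psi_N(R_N)$ and $\Lambda=\cup_N\Lambda_N$. By Lemma \ref{lem12}, $M_{pb}(T_0)<M$ and $M_{ext}(T_0)=\infty$. The chosen bases give complete biorthogonal systems $\{e_\lambda\}_{\lambda\in\Lambda}$ and $\{e_\lambda^\ast\}_{\lambda\in\Lambda}$ with $T_0e_\lambda=\lambda e_\lambda$ and $T_0^\ast e^\ast_\lambda=\lambda e^\ast_\lambda$. By \eqref{21}, $\sum_\lambda(1-\lambda)\|e_\lambda^\ast\|<\infty$. Hence $I-T_0$ is of trace class, and $\Lambda$ is the zero set of a Blaschke product $B$ with simple zeros.

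Let $B_\lambda$ be $B$ with the factor at $\lambda$ removed. Put $k_\lambda(z)=(1-\lambda^2)^{1/2}/(1-\lambda z)$ and $v_\lambda=B_\lambda k_\lambda$. These are unit vectors, each of the two systems is complete in $\mathcal K_B$, and
$$T_B^\ast k_\lambda=\lambda k_\lambda,\quad T_Bv_\lambda=\lambda v_\lambda,\quad (v_\lambda,k_\lambda)=B_\lambda(\lambda),\quad (v_\lambda,k_\nu)=0\ \text{ for }\nu\ne\lambda.$$
By \eqref{21} and the M\"obius invariance of $\varrho$, we have $|B_\lambda(\lambda)|\ge c_N/2$ for $\lambda\in\Lambda_N$. Choose $\alpha_\lambda\in\mathbb C$ with $\alpha_\lambda^2B_\lambda(\lambda)=1-\lambda$. Then $\sum_\lambda|\alpha_\lambda|\|e_\lambda^\ast\|<\infty$, so the operators
$$Xh=\sum_\lambda\alpha_\lambda(h,k_\lambda)e_\lambda,\qquad Yx=\sum_\lambda\alpha_\lambda(x,e^\ast_\lambda)v_\lambda$$
are bounded. They are quasiaffinities, by completeness and the orthogonality relations. Moreover, $XT_B=T_0X$, $YT_0=T_BY$, and $YX=I-T_B$.

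Since $1-z$ is outer, Proposition \ref{prop21} gives $T_1$ and $T_2$. They have no representing measures by Lemma \ref{lem12} (i). Finally, multiplying the corner of a polynomially bounded triangular $2\times2$ operator matrix by $t>0$ gives a similar operator. As $t\to0$, its polynomial bound tends to the larger of the bounds of the diagonal blocks. We apply this once for $T_1$ and twice for $T_2$. \end{proof}

\section{Preliminaries: Poisson integrals and Paley's inequality}

In Sections 3--6 an integer $n\ge1$ is fixed. Put
$$L_i=9^{ni},\quad r_i=2^{-1/(3^nL_i)}\quad(0\le i\le n),\qquad N_{ik}=3^{k-1}L_i\quad(1\le i,k\le n).$$
Then $r_i^{N_{ik}}\ge2^{-1/3}$, and so
\begin{equation}\label{31}
r_{i-1}^{L_i}=2^{-3^n}\le\tfrac18,\qquad \rho_{ik}:=r_i^{N_{ik}}-r_{i-1}^{N_{ik}}\ge\tfrac12\qquad(1\le i,k\le n).
\end{equation}
Let $\mathcal P_i$ be the Poisson operator defined by $\mathcal P_iz^j=r_i^{|j|}z^j$, $j\in\mathbb Z$, and put
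$$\Delta_i=\mathcal P_i-\mathcal P_{i-1},\qquad 1\le i\le n.$$
Each $\mathcal P_i$ is a compact contraction on $C(\TT)$ and on $L^2$. Put $H_+=H^2$ and $H_-=\{\overline x:x\in H^2\}$; both spaces contain the constants. For $f\in\AD$, $x\in H_+$, and $y\in H_-$ we have
\begin{equation}\label{32}
\mathcal P_i(fx)=(\mathcal P_if)(\mathcal P_ix),\qquad \mathcal P_i(\overline fy)=\overline{(\mathcal P_if)}(\mathcal P_iy).
\end{equation}

\begin{lemma}\label{lem31} If $f\in\AD$ and $x\in H_+\cup H_-$, then
$$\sum_{i=1}^n\|(\Delta_if)\mathcal P_{i-1}x\|_2^2\le4\|f\|_\infty^2\|x\|_2^2.$$\end{lemma}

\begin{proof} Neither side changes if $x$ is replaced by $\overline x$, so let $x\in H_+$. By \eqref{32},
$$(\Delta_if)\mathcal P_{i-1}x=\Delta_i(fx)-(\mathcal P_if)\Delta_ix.$$
Also, $\sum_i\|\Delta_ih\|_2^2\le\|h\|_2^2$ for $h\in H_+$, because $\sum_i(r_i^j-r_{i-1}^j)^2\le1$ for every $j\ge0$. Apply this to $h=fx$ and to $h=x$. \end{proof}

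Paley's inequality [P] states that there is an absolute constant $\kappa$ such that
$$\sum_k|\widehat h(p_k)|^2\le\kappa^2\|h\|_1^2,\qquad h\in H^1,$$
for all positive integers $p_k$ with $p_{k+1}\ge3p_k$. The letter $\kappa$ keeps this meaning throughout.

\begin{lemma}\label{lem32} Let $\tau$ be a state on a commutative unital $C^\ast$-algebra $\mathcal C$. Let $\Psi\colon C(\TT)\to\mathcal C$ be a bounded linear mapping which vanishes on $\AD$. If $p_1,\dots,p_n$ are positive integers with $p_{k+1}\ge3p_k$, and $v_1,\dots,v_n\in\mathcal C$ are unitary, then
$$\sum_{k=1}^n\bigl|\tau\bigl(v_k^\ast\Psi(z^{-p_k})\bigr)\bigr|^2\le\kappa^2\|\Psi\|^2.$$\end{lemma}

\begin{proof} Let $\chi$ be a character of $\mathcal C$. By the F. and M. Riesz theorem, the functional $\chi\circ\Psi$ is given by a measure $h\,dm$ with $h\in H^1$ and $\|h\|_1\le\|\Psi\|$. Since $\chi(\Psi(z^{-p_k}))=\widehat h(p_k)$ and $\chi$ is arbitrary, Paley's inequality gives
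$$\sum_k\Psi(z^{-p_k})^\ast\Psi(z^{-p_k})\le\kappa^2\|\Psi\|^2\cdot1.$$
It remains to note that $|\tau(v_k^\ast c)|^2\le\tau(c^\ast c)$ for $c\in\mathcal C$. \end{proof}

\section{Preliminaries: a right-angled Artin group}

Let $G$ be the group with generators $s_{ik}$, $1\le i\le n$, $0\le k\le n$, and relations
$$s_{ik}s_{jl}=s_{jl}s_{ik}\qquad\text{if }i=j\text{ or }k=l.$$
We say that $s_{ik}$ lies in row $i$ and in column $k$. The unit of $G$ is denoted by $e$.

We need two standard facts on right-angled Artin groups. First, $G$ is residually finite [HW]. Second, call a word in the generators and their inverses {\it reduced} if it has no subword $s^{\pm1}vs^{\mp1}$, where $s$ is a generator and all letters of $v$ commute with $s$. Then any two reduced words representing the same element differ by interchanges of adjacent commuting letters [HM], [C].

Let $\mathcal R_i$ and $\mathcal C_k$ be the subgroups generated by row $i$ and by column $k$. Passing to the abelianization of $G$, we see that they are free abelian on these generators, and that
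\begin{equation}\label{41}
\mathcal R_i\cap\mathcal R_j=\{e\}\quad(i\ne j),\qquad \mathcal R_i\cap\mathcal C_k=\{s_{ik}^p:p\in\mathbb Z\}.
\end{equation}
Let $\deg\colon G\to\mathbb Z$ be the homomorphism equal to $1$ on all generators. Put
$$\Sigma_i^0=\{g\in\mathcal R_i:\deg g=0\}\setminus\{e\},\qquad
\Sigma_i^1=\{g\in\mathcal R_i:\deg g=1\}\setminus\{s_{i0},\dots,s_{in}\}.$$
No element of $\Sigma_i^0\cup\Sigma_i^1$ is a power of a generator.

\begin{lemma}\label{lem41} There are sets $\Omega_1,\dots,\Omega_n\subset G$ such that every element of $G$ belongs to at most two of them, and $g(G\setminus\Omega_i)\subset\Omega_i$ for all $g\in\Sigma_i^0\cup\Sigma_i^1$.\end{lemma}

\begin{proof} For $w\in G$ let $F(w)$ be the set of generators $s$ such that some reduced word for $w$ begins with $s^{\pm1}$. Given any reduced word for $w$, we have $s\in F(w)$ if and only if $s^{\pm1}$ occurs in this word and all letters before its first occurrence commute with $s$. So the elements of $F(w)$ commute pairwise, and $F(w)$ is contained in one row or in one column. Put
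$$\Omega_i=\{w:\ F(w)\text{ meets row }i,\text{ and meets at most two rows in total}\}.$$
The first assertion is clear.

Fix $i$ and a coset $\mathcal R_iv$, where $v$ is chosen to have minimal word length in this coset. Then $F(v)$ does not meet row $i$. Let $w=cv$ with $c=\prod_ks_{ik}^{p_k}$. This word for $c$, followed by a reduced word for $v$, is reduced: otherwise a generator of row $i$ would belong to $F(v)$. Consequently, $F(w)$ contains every $s_{ik}$ with $p_k\ne0$, and the elements of $F(w)$ outside row $i$ belong to $F(v)$.

Suppose that $c\ne e$ and $w\notin\Omega_i$. Then $F(w)$ meets at least three rows, so it is contained in some column $k$. Hence $c$ is a power of $s_{ik}$, and $F(v)$ contains at least two elements of column $k$. Since $F(v)$ is itself contained in one row or column, the latter property determines $k$ from $v$. Thus there is a single $k$ such that
$$\mathcal R_iv\setminus\Omega_i\subset\{s_{ik}^pv:p\in\mathbb Z\}.$$
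Therefore, if $g\in\mathcal R_i$ and neither $w$ nor $gw$ belongs to $\Omega_i$, then $g$ is a power of a generator. \end{proof}

We shall use finite formal sums $a=\sum_{g\in G}a_g\otimes g$, whose coefficients $a_g$ are operators between two fixed Hilbert spaces. Products and adjoints are defined as in the group algebra $\mathbb C[G]$. For a unitary representation $\pi$ of $G$ put $\pi(a)=\sum_ga_g\otimes\pi(g)$. Let $\reg$ be the left regular representation on $\ell^2(G)$. The norm $\|a\|$ means $\|\reg(a)\|$, and inequalities between formal sums also refer to $\reg$. Put $\mathbb E(a)=a_e$. The mapping $\mathbb E$ is positive and contractive, since $a_e$ is a compression of $\reg(a)$.

The next estimate is modelled on the inequalities of Haagerup--Pisier [HP] and Voiculescu [V] for free variables. Related inequalities for graph products are proved in [CKL]. We need constants independent of $n$. This is why the generators, which commute along the columns, are excluded from $\Sigma_i^1$.

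\begin{lemma}\label{lem42} Let $\nu\in\{0,1\}$, and let $a_i$ be a formal sum supported on $\Sigma_i^\nu$, $1\le i\le n$. Then
$$\Bigl\|\sum_ia_i\Bigr\|\le2\max_i\|a_i\|+\sqrt2\,\Bigl\|\sum_i\mathbb E(a_i^\ast a_i)\Bigr\|^{1/2}+\sqrt2\,\Bigl\|\sum_i\mathbb E(a_ia_i^\ast)\Bigr\|^{1/2}.$$\end{lemma}

\begin{proof} Identify $a_i$ with $\reg(a_i)$. Let $P_i$ be the projection onto $\ell^2(\Omega_i)$, tensored with the identity, and let $Q_i=I-P_i$. By Lemma \ref{lem41}, $\sum_iP_i\le2I$ and $Q_ia_iQ_i=\mathbb O$. Thus
$$a_i=P_ia_iP_i+P_ia_iQ_i+Q_ia_iP_i.$$
For arbitrary operators $X_i$ we have $\|\sum_iP_iX_i\|\le\sqrt2\,\|\sum_iX_i^\ast X_i\|^{1/2}$. Taking $X_i=a_iP_i$, we get $\|\sum_iP_ia_iP_i\|\le2\max_i\|a_i\|$. The sum $a_i^\ast a_i$ is supported on $\Sigma_i^0\cup\{e\}$, so Lemma \ref{lem41} gives
$$Q_ia_i^\ast a_iQ_i=Q_i\bigl(\mathbb E(a_i^\ast a_i)\otimes I\bigr)Q_i\le\mathbb E(a_i^\ast a_i)\otimes I.$$
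Taking $X_i=a_iQ_i$, we obtain the second term of the estimate. The third term is obtained in the same way from the adjoints. \end{proof}

Fix normal subgroups $G_1\supset G_2\supset\dots$ of finite index in $G$ with $\cap_lG_l=\{e\}$. Let $\pi_l$ be the representation of $G$ by left translations on $\mathcal E_l=\ell^2(G/G_l)$. Let $L(G)$ be the von Neumann algebra generated by $\reg(G)$, and let $\tau$ be its canonical trace. We regard $\mathbb C[G]$ as a subalgebra of $L(G)$. For each $g\in G$,
\begin{equation}\label{42}
\operatorname{Tr}\pi_l(g)/\dim\mathcal E_l=\tau(g)\qquad\text{for all sufficiently large }l.
\end{equation}
Call a sequence of subspaces $\mathcal F_l\subset\mathcal E_l$ {\it large} if $\dim\mathcal F_l/\dim\mathcal E_l\to1$. The termwise intersection of finitely many large sequences is large.

Norm estimates for $\reg$ need not hold for $\pi_l$, but they can be recovered on large subspaces.

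\begin{lemma}\label{lem43} Let $\mathfrak A$ be a set of formal sums supported on a fixed finite subset of $G$, whose coefficients are compact operators from $\mathcal K$ to $\mathcal K'$. Suppose that $\mathfrak A$ is totally bounded in the norm $|a|_1=\sum_g\|a_g\|$, and that $\|a\|\le C$ for all $a\in\mathfrak A$, where $C>0$. Then there is a large sequence $\{\mathcal F_l\}_l$ such that
$$\|\pi_l(a)|_{\mathcal K\otimes\mathcal F_l}\|\le3C\qquad\text{for all }a\in\mathfrak A\text{ and all }l.$$\end{lemma}

\begin{proof} There are a finite set $\mathfrak A_0\subset\mathfrak A$ and a finite rank orthogonal projection $P$ on $\mathcal K$ such that the sums $a(P\otimes e)$, $a\in\mathfrak A_0$, form a $C$-net for $\mathfrak A$ in the norm $|\cdot|_1$. Since $\|\pi_l(\cdot)\|\le|\cdot|_1$, it suffices to obtain the bound $2C$ for each of these finitely many sums.

Let $b=(P\otimes e)a^\ast a(P\otimes e)$, with coefficients regarded as operators on $P\mathcal K$, and let $\xi_1,\dots,\xi_D$ be a basis of $P\mathcal K$. Let $Q_l$ be the spectral projection of the positive matrix $\pi_l(b)$ for the interval $(4C^2,\infty)$. By \eqref{42}, for every integer $p\ge1$,
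$$\limsup_l\frac{\operatorname{rank}Q_l}{\dim\mathcal E_l}\le\lim_l\frac{\operatorname{Tr}\pi_l(b^p)}{(4C^2)^p\dim\mathcal E_l}=\frac{\operatorname{Tr}\mathbb E(b^p)}{(4C^2)^p}\le\frac D{4^p}.$$
Hence $\operatorname{rank}Q_l/\dim\mathcal E_l\to0$. Put
$$\mathcal F_l=\{x\in\mathcal E_l:\ Q_l(\xi_j\otimes x)=0,\ 1\le j\le D\}.$$
The codimension of $\mathcal F_l$ is at most $D\operatorname{rank}Q_l$, and $P\mathcal K\otimes\mathcal F_l\subset\ker Q_l$. This gives the bound $2C$. \end{proof}

\begin{lemma}\label{lem44} Let $\delta\colon\AD\to\mathbb C[G]$ be linear, let $\{\mathcal F_l\}_l$ be a large sequence, and put
\begin{equation}\label{43}
\delta_l(f)=P_{\mathcal F_l}\pi_l(\delta(f))|_{\mathcal F_l},\qquad f\in\AD,
\end{equation}
where $P_{\mathcal F_l}$ is the orthogonal projection onto $\mathcal F_l$. If $\liminf_l\ext(\delta_l)<K$, then $\delta$ has a linear extension $\Phi\colon C(\TT)\to L(G)$ with $\|\Phi\|\le K$.\end{lemma}

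\begin{proof} After passing to a subsequence, we may assume that every $\delta_l$ has an extension $\Phi_l$ of norm at most $K$. Regard $\Phi_l(h)$ as an operator on $\mathcal E_l$ which vanishes on $\mathcal F_l^\perp$. Let $\mathcal M$ be the tracial ultraproduct of the algebras $\mathcal L(\mathcal E_l)$ along a free ultrafilter, see [BO, Appendix A]. By \eqref{42}, the mapping $g\mapsto(\pi_l(g))_l$ extends to a trace preserving embedding $L(G)\subset\mathcal M$. The sequence $(P_{\mathcal F_l})_l$ represents the unit of $\mathcal M$. So $h\mapsto(\Phi_l(h))_l$ is an $\mathcal M$-valued extension of $\delta$ of norm at most $K$. Compose it with the trace preserving conditional expectation of $\mathcal M$ onto $L(G)$. \end{proof}

\section{A mapping all of whose extensions have large norm}

For $1\le i,k\le n$ put $t_{ik}=s_{i0}s_{ik}^{-1}$. Define trigonometric polynomials with coefficients in the commutative algebra $\mathbb C[\mathcal R_i]$ by
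$$A_i(z)=\prod_{k=1}^n\frac{1+t_{ik}z^{-N_{ik}}}{\sqrt2},$$
$$W_i(z)=A_i(z)^\ast A_i(z)=\prod_{k=1}^n\Bigl(1+\frac{t_{ik}z^{-N_{ik}}+t_{ik}^{-1}z^{N_{ik}}}2\Bigr).$$
For $\alpha\in\{-1,0,1\}^n$ put $|\alpha|=\sum_k|\alpha_k|$, $t_i^\alpha=\prod_kt_{ik}^{\alpha_k}$, and $j(\alpha)=\sum_k\alpha_k3^{k-1}$. The integers $j(\alpha)$ are pairwise distinct, and
\begin{equation}\label{51}
W_i(z)=\sum_\alpha2^{-|\alpha|}\,t_i^\alpha\,z^{-j(\alpha)L_i}.
\end{equation}
We have $t_i^\alpha\in\Sigma_i^0$ for $\alpha\ne0$. The element $s_{i0}t_i^\alpha$ has degree $1$. It is a generator only if $\alpha=0$, or if $\alpha$ has a single nonzero entry and this entry is $-1$. Therefore,
\begin{equation}\label{52}
s_{i0}t_i^\alpha\in\Sigma_i^1\qquad\text{whenever }j(\alpha)>0.
\end{equation}
Put
$$\Theta_i(h)=\int_\TT(\Delta_ih)\,s_{i0}W_i\,dm\quad(h\in C(\TT)),\qquad
\delta(f)=\sum_{i=1}^n\Theta_i(f)\quad(f\in\AD).$$
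If $f\in\AD$, then $\Delta_if$ is analytic and has mean zero. By \eqref{51} and \eqref{52}, $\Theta_i(f)$ is then supported on $\Sigma_i^1$.

\begin{theorem}\label{thm51} If $\Phi\colon C(\TT)\to L(G)$ is a bounded linear extension of $\delta$, then
$$\|\Phi\|\ge\frac{\sqrt n}{8\kappa}-1.$$\end{theorem}

\begin{proof} Put $K=\|\Phi\|$ and
$$\gamma_{ik}=\tau\bigl(s_{ik}^{-1}\Phi(z^{-N_{ik}})\bigr),\qquad1\le i,k\le n.$$
For a subgroup $H$ of $G$, let $\mathbb E_H$ be the conditional expectation of $L(G)$ onto the von Neumann algebra $L(H)$ generated by $H$. It is a contraction which keeps the Fourier coefficients on $H$ and deletes the others. The algebras $L(\mathcal C_k)$ and $L(\mathcal R_i)$ are commutative.

{\it Columns.} Fix $k$. By \eqref{41}, $\mathcal C_k$ is disjoint from every $\Sigma_i^1$. Hence $\mathbb E_{\mathcal C_k}\circ\Phi$ vanishes on $\AD$. Lemma \ref{lem32}, with the frequencies $N_{1k},\dots,N_{nk}$, gives
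\begin{equation}\label{53}
\sum_{i=1}^n|\gamma_{ik}|^2\le\kappa^2K^2.
\end{equation}

{\it Rows.} Fix $i$, and put $\Psi_i=\mathbb E_{\mathcal R_i}\circ\Phi-\Theta_i$. By \eqref{41}, $\mathcal R_i$ is disjoint from $\Sigma_j^1$ for $j\ne i$. Hence $\Psi_i$ vanishes on $\AD$. For every character $\chi$ of $L(\mathcal R_i)$, the function $\chi(W_i(\cdot))$ is nonnegative and has integral $1$. Thus $\|\Theta_i\|\le2$ and $\|\Psi_i\|\le K+2$. By \eqref{51},
$$\Theta_i(z^{-N_{ik}})=\tfrac12\rho_{ik}\,s_{i0}t_{ik}^{-1}=\tfrac12\rho_{ik}\,s_{ik}.$$
Lemma \ref{lem32}, with the frequencies $N_{i1},\dots,N_{in}$, gives
\begin{equation}\label{54}
\sum_{k=1}^n|\gamma_{ik}-\tfrac12\rho_{ik}|^2\le\kappa^2(K+2)^2.
\end{equation}

Sum \eqref{53} over $k$ and \eqref{54} over $i$. By \eqref{31} and the triangle inequality,
$$\frac n4\le\Bigl(\sum_{i,k=1}^n\bigl(\tfrac12\rho_{ik}\bigr)^2\Bigr)^{1/2}\le\kappa\sqrt n\,(2K+2).$$
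This is the required estimate. \end{proof}

\section{Construction of the homomorphism}

We now place compressions of $\delta$ in the corner of a triangular homomorphism. As in Pisier's martingale construction [Pi, Section 2], the $i$-th increment of $f$ is paired with vectors evaluated at the preceding step. Poisson integrals take the place of conditional expectations.

Write $A_i(z)=\sum_gA_{i,g}(z)g$, where the $A_{i,g}$ are scalar trigonometric polynomials. Identifying a bounded function with the operator of multiplication by it, define formal sums
$$Y_i=\sum_g(A_{i,g}\mathcal P_{i-1}|_{H_+})\otimes g,\qquad
Z_i=\sum_g(A_{i,g}\mathcal P_{i-1}|_{H_-})\otimes gs_{i0}^{-1}.$$
Their coefficients are compact operators from $H_+$ to $L^2$ and from $H_-$ to $L^2$, respectively. For $f\in\AD$ put
$$a_i(f)=(\Delta_if)Y_i,\qquad b_i(f)=\overline{(\Delta_if)}Z_i,\qquad d_i(f)=Z_i^\ast(\Delta_if)Y_i.$$
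Let $a(f)$ and $b(f)$ be the columns with entries $a_i(f)$ and $b_i(f)$, $1\le i\le n$, and let $d(f)=\sum_id_i(f)$.

\begin{lemma}\label{lem61} If $f\in\AD$ and $\|f\|_\infty\le1$, then
$$\|a(f)\|\le6,\qquad\|b(f)\|\le6,\qquad\|d(f)\|\le16.$$\end{lemma}

\begin{proof} We omit $f$ from the notation. For $p\in\mathbb Z$, the compression of $\mathcal P_{i-1}z^p\mathcal P_{i-1}$ to $H_+$ or to $H_-$ has norm at most $r_{i-1}^{|p|}$, as one sees on the monomial basis. The sums $Y_i^\ast Y_i$ and $Z_i^\ast Z_i$ are the compressions of $\mathcal P_{i-1}W_i\mathcal P_{i-1}$ to these spaces. By \eqref{31} and \eqref{51},
\begin{equation}\label{61}
\|Y_i\|^2,\ \|Z_i\|^2\le1+2\sum_{j\ge1}8^{-j}\le2.
\end{equation}
Since $\|\Delta_if\|_\infty\le2$, it follows that $\|a_i\|^2\le8$, $\|b_i\|^2\le8$, and $\|d_i\|\le4$.

The coefficient of $W_i(z)$ at $e$ is $1$. Hence $(\mathbb E(a_i^\ast a_i)x,x)=\|(\Delta_if)\mathcal P_{i-1}x\|_2^2$ for $x\in H_+$, and the same formula holds for $b_i$ on $H_-$. By Lemma \ref{lem31},
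\begin{equation}\label{62}
\sum_i\mathbb E(a_i^\ast a_i)\le4I,\qquad\sum_i\mathbb E(b_i^\ast b_i)\le4I.
\end{equation}

Put $c_i=a_i^\ast a_i-\mathbb E(a_i^\ast a_i)\otimes e$. This sum is selfadjoint and is supported on $\Sigma_i^0$. It is a difference of two positive elements of norm at most $8$, so $\|c_i\|\le8$. Also,
$$\mathbb E(c_i^2)\le\mathbb E\bigl((a_i^\ast a_i)^2\bigr)\le8\,\mathbb E(a_i^\ast a_i).$$
By Lemma \ref{lem42} and \eqref{62}, $\|\sum_ic_i\|\le16+2\sqrt2\sqrt{32}=32$. Thus $\|a\|^2=\|\sum_ia_i^\ast a_i\|\le36$. The proof for $b$ is identical.

By \eqref{51}, $d_i$ is supported on the elements $s_{i0}t_i^\alpha$. The sesquilinear form of the corresponding coefficient is
\begin{equation}\label{63}
2^{-|\alpha|}\int_\TT z^{-j(\alpha)L_i}(\Delta_if)(\mathcal P_{i-1}x)\overline{(\mathcal P_{i-1}y)}\,dm,\qquad x\in H_+,\ y\in H_-.
\end{equation}
The function $(\Delta_if)(\mathcal P_{i-1}x)\overline{(\mathcal P_{i-1}y)}$ is analytic and vanishes at the origin. So \eqref{63} is zero unless $j(\alpha)>0$. By \eqref{52}, $d_i$ is supported on $\Sigma_i^1$. Since $d_i=Z_i^\ast a_i=b_i^\ast Y_i$, we get from \eqref{61} that
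$$d_i^\ast d_i\le2a_i^\ast a_i,\qquad d_id_i^\ast\le2b_i^\ast b_i.$$
Lemma \ref{lem42} and \eqref{62} now give $\|d\|\le8+2\sqrt2\sqrt8=16$. \end{proof}

\begin{theorem}\label{thm62} There are an index $l$ and a subspace $\mathcal F_l\subset\mathcal E_l$ such that the mapping $\delta_l$ defined by \eqref{43} has the following properties.

{\rm (i)} $\ext(\delta_l)\ge\sqrt n/(8\kappa)-2$.

{\rm (ii)} For every $t\in(0,1]$ there are an operator $T$ on a Hilbert space $\mathcal H$ and contractions $J\colon\mathcal F_l\to\mathcal H$, $P\colon\mathcal H\to\mathcal F_l$ such that
$$M_{pb}(T)\le1+66t\qquad\text{and}\qquad Pf(T)J=t^2\delta_l(f),\quad f\in\AD.$$\end{theorem}

\begin{proof} Let $f$ run over the unit ball of $\AD$. Since the operators $\Delta_i$ are compact on $C(\TT)$, each of the families $\{a(f)\}$, $\{b(f)\}$, $\{d(f)\}$ satisfies the assumptions of Lemma \ref{lem43}, with the constant from Lemma \ref{lem61}. Let $\{\mathcal F_l\}_l$ be the intersection of the three resulting large sequences. By Lemma \ref{lem44} and Theorem \ref{thm51},
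$$\liminf_l\ext(\delta_l)\ge\sqrt n/(8\kappa)-1.$$
Fix $l$ such that (i) holds and $\mathcal F_l\ne\{0\}$.

Put $\mathcal H_\pm=H_\pm\otimes\mathcal F_l$ and $\mathcal H_0=\oplus_{i=1}^n(L^2\otimes\mathcal E_l)$. Let $Y\colon\mathcal H_+\to\mathcal H_0$ and $Z\colon\mathcal H_-\to\mathcal H_0$ be the columns with entries $t\pi_l(Y_i)|_{\mathcal H_+}$ and $t\pi_l(Z_i)|_{\mathcal H_-}$. We define four contractive unital homomorphisms of $\AD$. On $\mathcal H_+$, let $u_+(f)$ be multiplication by $f$. On $\mathcal H_-$, let $u_-(f)$ be the adjoint of multiplication by $\overline f$. On $\mathcal H_0$, let
$$u_0(f)=\oplus_{i=1}^n\mathcal P_{i-1}f,\qquad u_1(f)=\oplus_{i=1}^n\mathcal P_if,$$
where the functions act by multiplication. By \eqref{32},
\begin{equation}\label{64}
Yu_+(f)=u_0(f)Y,\qquad u_-(f)Z^\ast=Z^\ast u_0(f).
\end{equation}
Put $D(f)=u_1(f)-u_0(f)$, and on $\mathcal H=\mathcal H_-\oplus\mathcal H_0\oplus\mathcal H_+$ put
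$$u(f)=\begin{pmatrix}u_-(f)&Z^\ast D(f)&Z^\ast D(f)Y\\ \mathbb O&u_1(f)&D(f)Y\\ \mathbb O&\mathbb O&u_+(f)\end{pmatrix}.$$
For $f,h\in\AD$ we have
$$\begin{aligned}D(fh)&=u_0(f)D(h)+D(f)u_1(h)\\
&=u_1(f)D(h)+D(f)u_0(h)\\
&=u_0(f)D(h)+D(f)D(h)+D(f)u_0(h).\end{aligned}$$
Together with \eqref{64}, these three identities give $u(fh)=u(f)u(h)$ in the entries $(1,2)$, $(2,3)$, and $(1,3)$, respectively. Also, $u(1)=I$. Thus $u$ is a unital homomorphism.

The entries above the diagonal are controlled by the choice of $\mathcal F_l$. Indeed,
$$D(f)Y=t\pi_l(a(f))|_{\mathcal H_+},\qquad(Z^\ast D(f))^\ast=t\pi_l(b(f))|_{\mathcal H_-},$$
$$Z^\ast D(f)Y=t^2(I\otimes P_{\mathcal F_l})\pi_l(d(f))|_{\mathcal H_+}.$$
For $\|f\|_\infty\le1$ their norms are at most $18t$, $18t$, and $48t^2$. Estimating the three diagonals of $u(f)$ separately, we obtain
$$\|u(f)\|\le1+18t+48t^2\le1+66t.$$
Put $T=u(z)$. Then $u=u_T$ and $M_{pb}(T)\le1+66t$.

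Let $J$ embed $\mathcal F_l$ as the constants in $\mathcal H_+$, and let $P$ take the constant term of the component in $\mathcal H_-$. Formula \eqref{63} with $x=y=1$ gives $Pf(T)J=t^2\delta_l(f)$. \end{proof}

\section{Operators without representing measures}

\begin{theorem}\label{thm71} Let $n\ge1$, $N=81^{n^2}$, and $0<t\le1$. There is an operator $R$ on a finite dimensional Hilbert space such that
$$R^N=\mathbb O,\qquad M_{pb}(R)\le1+66t,\qquad M_{ext}(R)\ge t^2\Bigl(\frac{\sqrt n}{8\kappa}-3\Bigr).$$\end{theorem}

\begin{proof} Take $\delta_l$, $T$, $J$, and $P$ from Theorem \ref{thm62}. By \eqref{51}, $\delta_l(z^p)=\mathbb O$ for $p\ge3^nL_n$, and
$$\sum_{p\ge0}\|\delta_l(z^p)\|\le n\sum_\alpha2^{-|\alpha|}=n2^n.$$
Hence
\begin{equation}\label{71}
\sum_{p\ge0}p\,\|\delta_l(z^p)\|\le n6^n9^{n^2}\le N.
\end{equation}

Let $\mathbf S_N$ be the compression of $U$ to the span of $1,z,\dots,z^{N-1}$, and put $v=N^{-1/2}\sum_{j=0}^{N-1}z^j$. Then $\mathbf S_N^N=\mathbb O$, and $(\mathbf S_N^pv,v)=1-p/N$ for $0\le p\le N$. For a polynomial $f$, the operator $f(T\otimes\mathbf S_N)$ is a compression of $f(T\otimes U)$. The latter is multiplication by the function $\zeta\mapsto f(\zeta T)$, $\zeta\in\TT$. Therefore $M_{pb}(T\otimes\mathbf S_N)\le M_{pb}(T)$.

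Let $R$ be the restriction of $T\otimes\mathbf S_N$ to the invariant subspace generated by $J\mathcal F_l\otimes v$. This subspace is finite dimensional, $R^N=\mathbb O$, and $M_{pb}(R)\le1+66t$. Put $J'x=Jx\otimes v$, and let $P'$ be the restriction of the contraction $h\otimes w\mapsto(w,v)Ph$ to this subspace. Then
$$P'R^pJ'=t^2(1-p/N)\,\delta_l(z^p),\qquad p\ge0;$$
for $p\ge N$ both sides vanish. Consequently, if $\Phi$ is a bounded linear extension of $u_R$, then
$$h\mapsto t^{-2}P'\Phi(h)J'+\sum_{p\ge0}\frac pN\,\widehat h(p)\,\delta_l(z^p)$$
extends $\delta_l$. By \eqref{71}, $\ext(\delta_l)\le t^{-2}\|\Phi\|+1$. It remains to apply Theorem \ref{thm62} (i). \end{proof}

\begin{theorem}\label{thm72} For every $\varepsilon>0$ there are cyclic operators $T_0$, $T_1$, $T_2$ on separable Hilbert spaces, with polynomial bounds at most $1+\varepsilon$, such that

{\rm (i)} $I-T_0$ is of trace class, and $T_0\sim T_B$ for a Blaschke product $B$ with simple zeros in $(0,1)$;

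{\rm (ii)} $T_1\sim S$ and $T_2\sim U$;

{\rm (iii)} none of $T_0$, $T_1$, $T_2$ has a representing measure.

In particular, their functional calculi have no bounded linear extensions to $C(\TT)$. None of them has a dilation, on any Banach space, to a polynomially bounded invertible isometry or to a scalar type spectral operator with spectrum in $\overline{\mathbb D}$.\end{theorem}

\begin{proof} Fix $t\in(0,1]$ with $66t<\varepsilon$. Theorem \ref{thm71}, applied with $n=1,2,\dots$, gives nilpotent matrices which satisfy the assumptions of Theorem \ref{thm22} with $M=1+\varepsilon$. That theorem yields (i)--(iii). The operators are cyclic because $T_B$, $S$, and $U$ are cyclic. The last assertions follow from Proposition \ref{prop11}. \end{proof}

\begin{remark} If $R^N=\mathbb O$ and $N\ge2$, then $h\mapsto\sum_{p=0}^{N-1}\widehat h(p)R^p$ extends $u_R$. The usual estimate of the Dirichlet kernel gives $M_{ext}(R)\le CM_{pb}(R)\log N$ with an absolute constant $C$. Thus, for fixed $\varepsilon>0$ and large $N$, the supremum of $M_{ext}(R)$ over all matrices with $R^N=\mathbb O$ and $M_{pb}(R)\le1+\varepsilon$ lies between constant multiples of $(\log N)^{1/4}$ and $\log N$. We have not determined its exact order.\end{remark}

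\section*{References}

[Bo] J. Bourgain, New Banach space properties of the disc algebra and $H^\infty$, {\it Acta Math.}, {\bf 152} (1984), 1--48.

[BO] N. P. Brown and N. Ozawa, {\it $C^\ast$-algebras and finite-dimensional approximations}, Grad. Stud. Math. {\bf 88}, AMS, 2008.

[CKL] M. Caspers, M. Klisse and N. S. Larsen, Graph product Khintchine inequalities and Hecke $C^\ast$-algebras: Haagerup inequalities, (non)simplicity, nuclearity and exactness, arXiv:1912.09061.

[C] R. Charney, An introduction to right-angled Artin groups, {\it Geom. Dedicata}, {\bf 125} (2007), 141--158.

[DP] K. R. Davidson and V. I. Paulsen, Polynomially bounded operators, {\it J. Reine Angew. Math.}, {\bf 487} (1997), 153--170.

[G] M. F. Gamal', Examples of cyclic polynomially bounded operators that are not similar to contractions, arXiv:2412.14130.

[HP] U. Haagerup and G. Pisier, Bounded linear operators between $C^\ast$-algebras, {\it Duke Math. J.}, {\bf 71} (1993), 889--925.

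[H] P. R. Halmos, Ten problems in Hilbert space, {\it Bull. Amer. Math. Soc.}, {\bf 76} (1970), 887--933.

[HM] S. Hermiller and J. Meier, Algorithms and geometry for graph products of groups, {\it J. Algebra}, {\bf 171} (1995), 230--257.

[HW] T. Hsu and D. T. Wise, On linear and residual properties of graph products, {\it Michigan Math. J.}, {\bf 46} (1999), 251--259.

[K] L. K\'erchy, Quasianalytic polynomially bounded operators, in {\it Operator Theory: the State of the Art}, Theta, Bucharest, 2016, 75--101.

[M] W. Mlak, Algebraic polynomially bounded operators, {\it Ann. Polon. Math.}, {\bf 29} (1974), 133--139.

[P] R. E. A. C. Paley, On the lacunary coefficients of power series, {\it Ann. of Math.}, {\bf 34} (1933), 615--616.

[Pa] V. I. Paulsen, {\it Completely bounded maps and operator algebras}, Cambridge Univ. Press, Cambridge, 2002.

[Pi] G. Pisier, A polynomially bounded operator on Hilbert space which is not similar to a contraction, {\it J. Amer. Math. Soc.}, {\bf 10} (1997), 351--369; arXiv:math/9602207.

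[SFBK] B. Sz.-Nagy, C. Foias, H. Bercovici and L. K\'erchy, {\it Harmonic analysis of operators on Hilbert space}, Springer, New York, 2010.

[V] D. Voiculescu, A strengthened asymptotic freeness result for random matrices with applications to free entropy, {\it Internat. Math. Res. Notices}, 1998, No. 1, 41--63.

\end{document}
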